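\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{\Large\bf Bounding the second Betti number of hyperk\"ahler
manifolds and crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
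\maketitle

\begin{abstract}
For every irreducible compact hyperk\"ahler manifold or orbifold $X$ of
complex dimension $2n\geq4$, we prove that
$b_2(X)\leq 11n-23+192/(n+6)$. The Hilbert scheme of two points on a K3
surface attains the bound. The result follows from an inequality between
Chern classes, which also shows that the Fujiki constant of $\ch_4$ is
positive, as conjectured by Sawon and by Beckmann and Song. As a
consequence, we bound the second Chen--Ruan cohomology group of any
projective symplectic orbifold with an irreducible hyperk\"ahler crepant
resolution.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}
\subsection{Overview}
Let $S$ be a K3 surface and $n\geq2$. The Hilbert--Chow morphism
$$\rho\colon \Hilb^n(S)\to\Sym^n(S)$$
is a crepant resolution. By Beauville \cite{Bea1}, its source is an
\emph{irreducible hyperk\"ahler manifold}, that is, a compact manifold
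carrying a metric with holonomy group $\Sp(n)$. For $n\geq2$, every known
manifold of this kind is a deformation of a crepant resolution: a Hilbert
scheme, a generalized Kummer variety, or one of O'Grady's two examples.
The second Betti numbers are $23$, $7$, $8$ and $24$.

The cup product for $\Hilb^n(S)$ is the Chen--Ruan product for the orbifold
$[\Sym^n(S)]$; see Lehn--Sorger \cite{LS}, Fantechi--G\"ottsche \cite{FG}
and Uribe \cite{U}. For other surfaces the comparison involves quantum
corrections. It was established by Cheong \cite{Ch} for toric surfaces, by
Li and Qin \cite{LQ} for simply connected projective surfaces, and by
Nesterov \cite{Ne} for all projective surfaces.

Such theorems compute the cohomology ring of a resolution that is already
at hand. In this article we turn, in the hyperk\"ahler case, to the
question of which rings can occur at all. Its first instance asks how large
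$H^2$ can be or, on the orbifold side, how many twisted sectors of age one
can be resolved. It is expected that each dimension contains only finitely
many deformation types of irreducible hyperk\"ahler manifolds
(cf.\ \cite{Bea2}), so $b_2$ should be bounded in terms of $n$.

Let $X$ be irreducible hyperk\"ahler of complex dimension $2n$, with
holomorphic symplectic form $\sigma$. For $\gamma\in H^8(X)$, put
$$C(\gamma)=\int_X\gamma\,(\sigma\bar\sigma)^{n-2}.$$
On characteristic classes, this is the Fujiki constant up to a positive
factor. The following conjecture is known to be closely tied to the size of
$b_2$. It is a variant of a question of Oberdieck, Song and Voisin
\cite{OSV} on Chern character numbers.

\begin{conj}[\cite{Saw,BS}]\label{conj}
If $n\geq2$, then $C(\ch_4)=\frac1{12}\,C(c_2^2-2c_4)$ is positive.
\end{conj}

For $n=2$, the conjecture holds and $b_2\leq23$; see Guan \cite{Gu} and
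Sawon \cite{Saw}. Fu and Menet \cite{FM} extend this bound to orbifolds.
For general $n$, Sawon \cite{Saw} and Beckmann--Song \cite{BS} show that
Conjecture \ref{conj} implies a bound for $b_2(X)$ in terms of the
characteristic classes of $X$. Kim and Laza \cite{KL} obtain a different
conditional bound from a conjecture on the Looijenga--Lunts--Verbitsky
decomposition. To our knowledge, Conjecture \ref{conj} has remained open
for every $n\geq3$, and no unconditional bound for $b_2$ has been available
in those dimensions.

Our main result settles both points. It also applies to orbifolds.

\begin{thm}\label{main}
Let $X$ be a compact connected Riemannian manifold or orbifold of real
dimension $4n$ with holonomy group $\Sp(n)$, where $n\geq2$. Then
$C(c_2^2)>0$, and
\begin{equation}\label{e:main}
\frac{5(n+6)}{13n^2+51n+30}\ \leq\ \frac{C(c_2^2-2c_4)}{C(c_2^2)}
\ \leq\ \frac{5}{b_2(X)+2n-4}.
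\end{equation}
In particular, Conjecture \ref{conj} is true.
\end{thm}

The right-hand inequality is that of Sawon and Beckmann--Song, and the
left-hand one is new. Comparing the two ends eliminates the Chern classes.

\begin{cor}\label{betti}
Under the same hypotheses,
$$b_2(X)\ \leq\ 11n-23+\frac{192}{n+6}\ \leq\ 11n+1 .$$
Thus $b_2(X)\leq 23,\ 31,\ 40,\ 49$ in complex dimensions $4,\ 6,\ 8,\ 10$
respectively.
\end{cor}

For crepant resolutions we obtain the following, with no condition on the
holonomy of the orbifold.

\begin{cor}\label{CR}
Let $\cX$ be a projective symplectic orbifold of dimension $2n\geq4$ whose
coarse moduli space has a projective crepant resolution by an irreducible
hyperk\"ahler manifold. Then
$$b_2(\cX)+\#\{\text{twisted sectors of $\cX$ of age }1\}
\ \leq\ 11n-23+\frac{192}{n+6}.$$
\end{cor}

Both inequalities in \eqref{e:main} are equalities for $\Hilb^2(S)$, and
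the Hilbert schemes show that the order $1/n$ of the lower bound cannot be
improved. We do not claim that the constants are optimal for $n\geq3$.
Whether $b_2$ has a bound independent of $n$ remains open.

The proof rests on a Hodge index theorem on the frame bundle of $X$. We
apply it to a quadratic expression in the curvature, using a polarization
that degenerates so that only a quaternionic plane contributes. The index
theorem combines the quaternionic Dolbeault calculus of Verbitsky \cite{V}
and Alesker--Verbitsky \cite{AV} with the idea behind the mixed Hodge index
theorem of K\"ahler geometry \cite{Gr,DN}. The curvature invariants and the
Jacobi identity that relates them come from Rozansky--Witten theory
\cite{RW,Ka,HS}.

\subsection{Outline}
Sect.~\ref{s:frame} contains the index theorem. In Sect.~\ref{s:curv}, we
derive from it two opposite inequalities between a pair of curvature
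integrals. These are combined in Sect.~\ref{s:proof}, where we also compare
the Hilbert scheme with the symmetric product.

\subsection{Setting}
From now on, $X$ is as in Theorem \ref{main}. Orbifolds are effective, and
their Chern classes are those of the orbifold tangent bundle. We fix a
parallel complex structure on $X$ and a parallel holomorphic symplectic
form $\sigma$. By Bochner's principle, $H^{0,2}(X)=\bC\bar\sigma$.

\paragraph{Notation:}
\begin{enumerate}
\item $E=\bC^{2n}$ has the unitary basis $e_1,e_{1'},\dots,e_n,e_{n'}$,
with dual basis $\psi_1,\psi_{1'},\dots,\psi_n,\psi_{n'}$ and symplectic
form $\om=\sum_{i=1}^n\psi_i\wedge\psi_{i'}$. Wedge products of covectors
are evaluated as determinants.

\item $j\colon E\to E$ is the antilinear map with $je_i=e_{i'}$ and
$je_{i'}=-e_i$. We put $e^a=je_a$. Repeated indices $a,b,c$ are summed over
all $2n$ values.

\item For a multilinear form $T$ on $E$, let
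$(jT)(u,v,\dots)=\overline{T(j^{-1}u,j^{-1}v,\dots)}$. A form of even
degree is \emph{real} if $jT=T$. For example, $\om$ is real.

\item For $\al,\beta\in E^*$, let $\br{\al,\beta}=\al(e_a)\beta(e^a)$. This
pairing is skew, and
\begin{equation}\label{e:pos}
\br{\al,j\al}=|\al|^2,\qquad
\al\wedge j\al\wedge\om^{n-1}=\tfrac1n|\al|^2\,\om^n .
\end{equation}

\item $\Pi\subset E$ is the quaternionic plane spanned by
$e_1,e_{1'},e_2,e_{2'}$.

\item $(N)_k=N(N+1)\cdots(N+k-1)$.
\end{enumerate}

\section{The frame bundle}\label{s:frame}
\subsection{Some definitions}
After rescaling $\sigma$, the holonomy bundle $P$ of $X$ consists of the
unitary frames $\xi\colon E\to T^{0,1}_xX$ with $\xi^*\bar\sigma=\om$. It
is a compact connected manifold even when $X$ is an orbifold. We give it
the $\Sp(n)$-invariant probability measure that projects to the normalized
volume of $X$.

For $u\in E$, let $D_u$ be the complex vector field on $P$ whose value at
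$\xi$ is the horizontal lift of $\xi(u)$, and put
$D'_u=\overline{D_{j^{-1}u}}$. Both fields are divergence free and
complex linear in $u$. Tensors on $X$ are regarded as equivariant functions
on $P$. We use three standard facts of hyperk\"ahler geometry; see
\cite{Sal,RW,HS}.
\begin{enumerate}
\item[(a)] We have $[D_u,D_v]=[D'_u,D'_v]=0$. The bracket $[D_u,D'_v]$ is
the vertical field that acts on tensors by the curvature
$F(u,v)\colon P\to\mathfrak{sp}(E)$. The form
$$R(u,v,w,w')=\om(F(u,v)w,w')$$
is real and totally symmetric.

\item[(b)] The derivative $D_uR(v,\cdot,\cdot,\cdot)$ is symmetric in $u$
and $v$ (the second Bianchi identity).

\item[(c)] The real harmonic $2$-forms $\beta$ that have type $(1,1)$ for
every parallel complex structure form a space of dimension $b_2(X)-3$. For
each of them, $A(u,v)=\beta(\xi u,\overline{\xi j^{-1}v})$ is real and
symmetric, and $D_uA(v,\cdot)$ is symmetric in $u$ and $v$.
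\end{enumerate}

Consider the graded commutative algebra
$$\cA^k=C^\infty(P,\Lambda^kE^*).$$
Its elements are \emph{not} required to be equivariant. It carries the
pointwise action of $j$ and the odd derivations
$$\partial=\psi_a\wedge D_{e_a},\qquad \partial'=\psi_a\wedge D'_{e_a}.$$
The definitions and (a) give
\begin{equation}\label{e:dd}
\partial^2=0,\qquad \partial\partial'=-\partial'\partial,\qquad
j\partial=\partial'j,\qquad j\partial'=-\partial j .
\end{equation}
We call $\phi$ \emph{closed} if $\partial\phi=\partial j\phi=0$. The closed
elements form a subalgebra containing the constants $\Lambda^*E^*$. We
write $\phi\equiv\phi'$ if $\phi-\phi'$ is in the image of $\partial$.

For $\phi\in\cA^{2n}$, let $\int\phi$ be the mean of the function
$\phi/\om^n$ on $P$. Since the $D_u$ are divergence free, $\int$ vanishes
on the image of $\partial$. Hence a congruence may be multiplied by a
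closed element and integrated.

The equivariant elements of $\cA^k$ are the $(0,k)$-forms on $X$, and
$\partial$ acts on them as the Dolbeault operator. As
$H^{0,2}(X)=\bC\bar\sigma$, every closed equivariant $\phi\in\cA^2$
satisfies
\begin{equation}\label{e:H02}
\phi\equiv\Big(\int\phi\wedge\om^{n-1}\Big)\,\om .
\end{equation}

\subsection{Closed and exact elements}
For fixed $u,v,w\in E$, we write
$$R(u,v,w)=R(u,v,w,\cdot)\in\cA^1 .$$
Let $\mathcal K$ be the real span of $\om$ and the tensors $A$ in (c). It
has dimension
$$m=b_2(X)-2\geq1.$$
For $\kappa\in\mathcal K$, we write $\kappa(u)=\kappa(u,\cdot)\in\cA^1$.
Reality means that $jR(u,v,w)=R(ju,jv,jw)$ and $j\kappa(u)=\kappa(ju)$. By
(b) and (c), all these elements are closed.

\begin{lem}\label{l:exact}
For $u,v\in E$ and $\kappa\in\mathcal K$,
$$J(u):=R(u,u,e_c)\wedge R(u,u,e^c)\equiv0,\qquad
R(u,v,e_c)\wedge\kappa(e^c)\equiv0 .$$
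\end{lem}
\begin{proof}
Let $T$ be $R$ or one of the tensors $A$, and let
$\phi=T(u_1,\dots,u_k,\cdot)$, where $k=3$ or $1$. As $\partial\phi=0$,
$$\partial(D'_v\phi)=\psi_a\wedge[D_{e_a},D'_v]\phi
=\psi_a\wedge\big(F(e_a,v)T\big)(u_1,\dots,u_k,\cdot).$$
The action of $F(e_a,v)$ on the last argument contributes nothing, because
$F(e_a,v)e_b$ is symmetric in $a$ and $b$. For the other arguments, we use
$\psi_a\,F(e_a,v)u=R(u,v,e^c)\,e_c$. This gives
$$\sum_{r=1}^kR(u_r,v,e^c)\wedge
T(u_1,\dots,u_{r-1},e_c,u_{r+1},\dots,u_k,\cdot)\equiv0 .$$
Note that $e^c\otimes e_c=-e_c\otimes e^c$. Taking $T=R$ and
$u_1=u_2=u_3=v$ proves the first congruence. Taking $T=A$ proves the second
for $\kappa=A$. For $\kappa=\om$, the left-hand side of the second
congruence is zero by the symmetry of $R$.
\end{proof}

\subsection{The index theorem}
\begin{prop}\label{p:index}
Let $s=\sum_{i=1}^nt_i\,\psi_i\wedge\psi_{i'}$, where the $t_i$ are
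positive constants. If $\zeta\in\cA^2$ is closed and
$\int\zeta\wedge s^{n-1}=0$, then
$$\int\zeta\wedge j\zeta\wedge s^{n-2}\leq0 .$$
\end{prop}
\begin{proof}
Write $\zeta=\zeta_1+\sqrt{-1}\,\zeta_2$ with $\zeta_1,\zeta_2$ real. Both
parts satisfy the hypotheses, and
$\zeta\wedge j\zeta=\zeta_1^2+\zeta_2^2$. So we may assume that $\zeta$ is
real.

Let $f$ be a real function on $P$. By \eqref{e:dd}, $\partial\partial'f$ is
real and closed. Moreover, $\partial\partial'f\wedge s^{n-1}=(Lf)\,s^n$,
where
$$L=\frac1n\sum_{i=1}^n\frac1{t_i}
\big(D_{e_i}\overline{D_{e_i}}+D_{e_{i'}}\overline{D_{e_{i'}}}\big).$$
The operator $L$ preserves real functions, so it equals its real part. It
is therefore a combination, with positive constant coefficients, of the
squares of the fields $\operatorname{Re}D_{e_a}$ and
$\operatorname{Im}D_{e_a}$.

These fields span the horizontal distribution. They are real analytic,
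since the metric is Einstein. Any two points of $P$ are joined by a
horizontal path, since the holonomy group is $\Sp(n)$. By Nagano's theorem
\cite{Na}, the iterated brackets of a family of analytic vector fields span
the tangent spaces of its orbits, so here they span $TP$ everywhere. By
H\"ormander's theorem \cite{Ho}, $L$ is then hypoelliptic and satisfies an
estimate $\|f\|_{H^\epsilon}\leq C(\|Lf\|_{L^2}+\|f\|_{L^2})$ with
$\epsilon>0$. It is also symmetric, and its kernel consists of the
constants. As $P$ is compact, every smooth real function of mean zero has
the form $Lf$ with $f$ smooth and real.

We can thus choose $f$ so that $\eta=\zeta+\partial\partial'f$ satisfies
$\eta\wedge s^{n-1}=0$ at every point. Real $2$-forms on $E$ correspond to
quaternionic Hermitian forms via $u\mapsto\eta(u,ju)$, and $s$ is positive
definite. Diagonalizing at a point of $P$, we get
$$s=\sum_i\phi_i\wedge j\phi_i,\qquad
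\eta=\sum_i\lambda_i\,\phi_i\wedge j\phi_i,\qquad
\lambda_i\in\mathbb R,\quad\sum_i\lambda_i=0 .$$
It follows that
$$\eta^2\wedge s^{n-2}=-\frac{\sum_i\lambda_i^2}{n(n-1)}\,s^n .$$
Since $\eta^2\equiv\zeta^2$, integration completes the proof.
\end{proof}

\section{Curvature integrals}\label{s:curv}
\subsection{The upper bound}
For skew bilinear maps $B,B'\colon E\times E\to\cA^2$, put
$$\tr B=B(e_a,e^a),\qquad B\cdot B'=B(e_a,e_b)\wedge B'(e^a,e^b).$$
One such map is
$$M(u,v)=R(u,e_b,e_c)\wedge R(v,e^b,e^c).$$
We will compare the two numbers
$$\theta=\int\tr M\wedge\om^{n-1},\qquad
\tau=\int(M\cdot M)\wedge\om^{n-2}.$$
By \eqref{e:pos}, $\theta$ is a positive multiple of $\|R\|_{L^2}^2$, so
$\theta>0$. By \eqref{e:H02}, $\tr M\equiv\theta\om$.

The next inequality is due to Sawon \cite{Saw} and Beckmann--Song
\cite{BS}. We include a proof in the present notation.

\begin{prop}\label{p:upper}
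$(b_2(X)+2n-2)\,\tau\leq\theta^2$.
\end{prop}
\begin{proof}
By \eqref{e:pos}, the symmetric form
$\int\kappa(e_a)\wedge\kappa'(e^a)\wedge\om^{n-1}$ on $\mathcal K$ is
positive definite. Choose an orthonormal basis $\kappa_1,\dots,\kappa_m$.
By \eqref{e:H02}, $\kappa_r(e_a)\wedge\kappa_{r'}(e^a)\equiv\delta_{rr'}\om$.
Put $K(u,v)=\sum_r\kappa_r(u)\wedge\kappa_r(v)$. Then
$$\tr K\equiv m\om,\qquad K\cdot K\equiv-m\om^2,\qquad M\cdot K\equiv0,$$
the last by Lemma \ref{l:exact}.

For real $t$, let $B=M+tK$ and $B_0(u,v)=B(u,v)-\frac1{2n}\om(u,v)\tr B$.
The bilinear form $\int B_0(u,v)\wedge\om^{n-1}$ on $E$ is
$\Sp(n)$-invariant and traceless, hence zero. We may therefore apply
Proposition \ref{p:index} with $s=\om$ to each $B_0(e_a,e_b)$. Summing over
$a$ and $b$ gives
$$0\geq\int\Big(B\cdot B-\frac{(\tr B)^2}{2n}\Big)\wedge\om^{n-2}
=\tau-mt^2-\frac{(\theta+mt)^2}{2n}.$$
For $t=-\theta/(m+2n)$, this reads $\tau\leq\theta^2/(m+2n)$.
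\end{proof}

\subsection{Symbols of quartic invariants}\label{s:symbol}
Let $\Phi$ be an $\Sp(n)$-invariant homogeneous polynomial of degree four
on $\Sym^4E^*$. Its \emph{symbol} is the coefficient of $t_1t_2t_3t_4$ in
$$\Phi\big(t_1\al_1^{\otimes4}+\dots+t_4\al_4^{\otimes4}\big),
\qquad \al_i\in E^*.$$
Fourth powers span $\Sym^4E^*$, so the symbol determines $\Phi$. We may
thus define a linear functional on symbols by
$$\ell(\text{symbol of }\Phi)=\frac{8}{n(n-1)}\times
\big(\text{mean of $\Phi(R)$ on }P\big).$$

Write $\br{ik}=\br{\al_i,\al_k}$ and $\al_{ik}=\al_i\wedge\al_k$, and put
$$x=\br{12}\br{34},\qquad y=\br{13}\br{42},\qquad z=\br{14}\br{23},\qquad
p=x+y+z.$$
Then $p$ is the Pfaffian of the matrix $(\br{ik})$, and
\begin{equation}\label{e:pf}
\al_{12}\wedge\al_{34}\wedge\om^{n-2}=\frac{p}{n(n-1)}\,\om^n .
\end{equation}
A cyclic permutation of $\al_2,\al_3,\al_4$ fixes $\al_{12}\wedge\al_{34}$
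and permutes $x,y,z$ cyclically. We denote the sum over these three
permutations by $\sum_{\rm cyc}$, and set
$$\Sigma_3=\sum_{\rm cyc}x^3,\qquad \Sigma_{21}=\sum_{\rm cyc}x^2(y+z).$$

\begin{lem}\label{l:ell}
The polynomials $p\Sigma_3$, $p\Sigma_{21}$ and $p\,xyz$ are symbols, and
$$\ell(p\Sigma_3)=\theta^2,\qquad \ell(p\Sigma_{21})=-2\tau,\qquad
\ell(p\,xyz)=-\tau/6 .$$
Consequently,
\begin{equation}\label{e:ell}
\ell\big(p^2(x^2+y^2+z^2)\big)=\theta^2-2\tau,\qquad
\ell(p^4)=\theta^2-7\tau .
\end{equation}
\end{lem}
\begin{proof}
Substituting $\sum_it_i\al_i^{\otimes4}$ for $R$, we find
\begin{align*}
M(u,v)&=\sum_{i<k}t_it_k\br{ik}^2\al_{ik}(u,v)\,\al_{ik},\qquad
\tr M=2\sum_{i<k}t_it_k\br{ik}^3\al_{ik},\\
J(u)&=2\sum_{i<k}t_it_k\br{ik}\,\al_i(u)^2\al_k(u)^2\,\al_{ik}.
\end{align*}
Also, $\al_{12}(e_a,e_b)\,\al_{34}(e^a,e^b)=-2(y+z)$. By \eqref{e:pf}, the
invariants $(\tr M)^2\wedge\om^{n-2}/\om^n$ and
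$(M\cdot M)\wedge\om^{n-2}/\om^n$ have symbols
$$\frac{8\,p\Sigma_3}{n(n-1)}\qquad\text{and}\qquad
-\frac{4\,p\Sigma_{21}}{n(n-1)}.$$
Their means are $\theta^2$ and $\tau$, which gives the first two values.

Next, average $J(u)\wedge J(ju)\wedge\om^{n-2}/\om^n$ over a standard
complex Gaussian vector $u\in E$. The result is a quartic invariant, and
its mean on $P$ is zero by Lemma \ref{l:exact}. The expectation of
$\al(u)\beta(ju)$ is $\br{\al,\beta}$. By Wick's formula, that of
$\al_1(u)^2\al_2(u)^2\al_3(ju)^2\al_4(ju)^2$ is $4(y^2+z^2-4yz)$. So the
symbol is a nonzero multiple of
$$p\sum_{\rm cyc}x(y^2+z^2-4yz)=p\,(\Sigma_{21}-12xyz),$$
which gives the third value. Finally, \eqref{e:ell} follows from
$p(x^2+y^2+z^2)=\Sigma_3+\Sigma_{21}$ and $p^3=\Sigma_3+3\Sigma_{21}+6xyz$.
\end{proof}

\begin{lem}\label{l:chern}
There is a constant $\gamma>0$ such that
$$C(c_2^2)=\gamma\,(\theta^2-2\tau),\qquad C(c_2^2-2c_4)=5\gamma\,\tau .$$
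\end{lem}
\begin{proof}
A frame $\xi$ identifies $E$ with $T^{0,1}$ by $u\mapsto\xi u$ and with
$T^{1,0}$ by $v\mapsto\overline{\xi j^{-1}v}$. Under these maps
$\bar\sigma$ and $\sigma$ both become $\om$, and $F$ is the curvature form
of $T^{0,1}$. By Chern--Weil theory, $(2\pi)^{-4}(\tr F^2)^2$ and
$(2\pi)^{-4}\tr F^4$ represent $4c_2^2$ and $2(c_2^2-2c_4)$.

If $R=\sum_it_i\al_i^{\otimes4}$, then
$F(u,v)=\sum_it_i\al_i(u)\al_i(v)N_i$, where $N_i$ is the endomorphism
defined by $\om(N_iw,w')=\al_i(w)\al_i(w')$. We have
$$\tr(N_1N_2)=-\br{12}^2,\qquad
\tr(N_1N_2N_3N_4)=\br{12}\br{23}\br{34}\br{41}=-xz .$$
Multiply $(\tr F^2)^2$ and $\tr F^4$ by $(\sigma\bar\sigma)^{n-2}$, divide
by $(\sigma\bar\sigma)^n$, and use \eqref{e:pf} on both $T^{0,1}$ and
$T^{1,0}$. Up to a common positive factor, the resulting invariants have
symbols
$$p^2(x^2+y^2+z^2)\qquad\text{and}\qquad
-p^2(xy+yz+zx)=\tfrac12\big(p^2(x^2+y^2+z^2)-p^4\big).$$
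By \eqref{e:ell}, $\ell$ takes the values $\theta^2-2\tau$ and
$\frac52\tau$ on them.
\end{proof}

\subsection{Averaging over quaternionic planes}
The lower bound for $\tau$ requires one integral over $\Sp(n)$, taken with
respect to the Haar probability measure:
$$G_n=\int_{\Sp(n)}\al_{12}(ge_1,ge_2)^2\;\al_{34}(ge_{1'},ge_{2'})^2\;
(\al_{12}\wedge\al_{34})(ge_1,ge_{1'},ge_2,ge_{2'})\,dg .$$

\begin{lem}\label{l:average}
$G_n$ is a positive multiple of $p\,(k_0x^2+k_1xp+k_2p^2)$, where
$$k_0=8n^2-4n,\qquad k_1=-19n^2-22n,\qquad k_2=11n^2+29n+18 .$$
\end{lem}
\begin{proof}
Suppose first that $n=2$. The last factor of the integrand is then $p$.
Equip $\Lambda^2E^*$ with the invariant symmetric form
$(\beta,\beta')=\frac12\beta(e_a,e_b)\beta'(e^a,e^b)$. We have
$$(\om,\om)=2,\quad(\al_{12},\om)=\br{12},\quad
(\al_{12},\al_{12})=\br{12}^2,\quad(\al_{12},\al_{34})=x-p .$$
Let $\beta$ and $\beta'$ be the projections of $\al_{12}$ and $\al_{34}$ to
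$\om^\perp$. Then
$$(\beta,\beta')=\tfrac x2-p,\qquad
(\beta,\beta)(\beta',\beta')=\tfrac{x^2}4 .$$
The group $\Sp(2)$ acts on the five-dimensional space $\om^\perp$ as
$\mathrm{SO}(5)$. Evaluation on $(e_1,e_2)$ is the pairing with a null
vector of $\om^\perp$, and evaluation on $(e_{1'},e_{2'})$ is the pairing
with the conjugate vector. The square of a null vector lies in the
traceless part of $\Sym^2(\om^\perp)$, which is irreducible. By Schur
orthogonality, $G_2$ is a positive multiple of $p$ times the pairing of the
traceless parts of $\beta^2$ and $\beta'^2$, that is, of
\begin{equation}\label{e:G2}
p\Big((\beta,\beta')^2-\tfrac15(\beta,\beta)(\beta',\beta')\Big)
=p\Big(\frac{x^2}5-xp+p^2\Big).
\end{equation}

Now let $n\geq2$ be arbitrary. We use two facts from classical invariant
theory \cite{GW}. First, the $\Sp(n)$-invariant polynomials in
$\al_1,\dots,\al_4$ form the polynomial ring in the six variables
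$\br{ik}$, $i<k$. Second, under the group $\GL_4$ of linear substitutions
of the $\al_i$, this ring is the direct sum of the pairwise nonisomorphic
irreducible modules $p^k\cH_l$ for $k,l\geq0$. Here $\cH_l$ is the space of
homogeneous polynomials of degree $l$ in the six variables that are
annihilated by
$$\Delta=\frac{\partial^2}{\partial\br{12}\,\partial\br{34}}
+\frac{\partial^2}{\partial\br{13}\,\partial\br{42}}
+\frac{\partial^2}{\partial\br{14}\,\partial\br{23}} .$$

Regard a polynomial $f$ in the six variables as an invariant of four
covectors on $\Pi$, and define
$$(\cT f)(\al_1,\dots,\al_4)=\int_{\Sp(n)}
f\big(g^*\al_1|_\Pi,\dots,g^*\al_4|_\Pi\big)\,dg .$$
Averaging first over the subgroup $\Sp(2)$ that acts on $\Pi$ shows that
$G_n=\cT G_2$. The operator $\cT$ commutes with $\GL_4$, so it acts on
$p^k\cH_l$ by a scalar $\mu_{k,l}$.

To find this scalar, take $f=p^k\br{12}^l\in p^k\cH_l$. Let $\al_1,\al_3$
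be independent standard complex Gaussian covectors, and let $\al_2=j\al_1$
and $\al_4=j\al_3$. Then $\br{12}=|\al_1|^2$ and
$p=|\al_1|^2|\al_3^\perp|^2$, where $\al_3^\perp$ is the component of
$\al_3$ orthogonal to $\al_1$ and $\al_2$. With $N=2n$, the expectation of
$f$ is therefore $(N)_{k+l}(N-2)_k$. The expectation of $\cT f$ is the same
expression with $N=4$, because a standard Gaussian covector restricts to
one on $\Pi$. Hence
$$\mu_{k,l}=\frac{(4)_{k+l}\,(2)_k}{(N)_{k+l}\,(N-2)_k}.$$
In particular,
\begin{equation}\label{e:mu}
\mu_{1,4}:\mu_{2,2}:\mu_{3,0}=56N(N-1):21N(N+4):12(N+3)(N+4).
\end{equation}

Since $\Delta x=1$, $\Delta p=3$, $\Delta x^2=4x$, $\Delta(xp)=5x+p$ and
$\Delta p^2=8p$, we have
$$h_2:=x-\tfrac13p\in\cH_2,\qquad
h_4:=x^2-\tfrac45xp+\tfrac1{10}p^2\in\cH_4 .$$
The polynomial \eqref{e:G2} equals
$\frac15\,ph_4-\frac{21}{25}\,p^2h_2+\frac7{10}\,p^3$. By \eqref{e:mu},
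$G_n$ is a positive multiple of
$$40N(N-1)\,ph_4-63N(N+4)\,p^2h_2+30(N+3)(N+4)\,p^3 .$$
On expanding, this is $20\,p\,(k_0x^2+k_1xp+k_2p^2)$.
\end{proof}

\subsection{The lower bound}
\begin{prop}\label{p:lower}
$(n+6)\,\theta^2\leq(n+3)(13n+14)\,\tau$.
\end{prop}
\begin{proof}
For $u,v\in E$, consider the closed element
$$Z(u,v)=R(u,u,e_c)\wedge R(v,v,e^c)-R(u,v,e_c)\wedge R(u,v,e^c)\in\cA^2.$$
Let $\zeta=Z(e_1,e_2)$, so that $j\zeta=Z(e_{1'},e_{2'})$. For
$\epsilon>0$, put
$$s_\epsilon=\epsilon\,(\psi_1\wedge\psi_{1'}+\psi_2\wedge\psi_{2'})
+\sum_{i=3}^n\psi_i\wedge\psi_{i'} .$$

For $|\lambda|=1$, let $g\in\Sp(n)$ multiply $e_1$ by $\lambda$ and
$e_{1'}$ by $\lambda^{-1}$, and fix the other basis vectors. It preserves
$s_\epsilon$, and $Z(u,v)$ is quadratic in $u$. So right translation by $g$
on $P$ multiplies the function $\zeta\wedge s_\epsilon^{n-1}/\om^n$ by
$\lambda^2$. It follows that $\int\zeta\wedge s_\epsilon^{n-1}=0$.
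Proposition \ref{p:index} now gives
$\int\zeta\wedge j\zeta\wedge s_\epsilon^{n-2}\leq0$. Letting
$\epsilon\to0$, we conclude that the function
\begin{equation}\label{e:test}
\big(Z(e_1,e_2)\wedge Z(e_{1'},e_{2'})\big)(e_1,e_{1'},e_2,e_{2'})
\end{equation}
has nonpositive mean on $P$.

The expression \eqref{e:test} is a quartic polynomial in $R$. Its mean does
not change if we replace this polynomial by its $\Sp(n)$-average $\Phi$.
For $R=\sum_it_i\al_i^{\otimes4}$, we have
$$Z(u,v)=\sum_{i<k}t_it_k\br{ik}\,\al_{ik}(u,v)^2\,\al_{ik},$$
so the symbol of $\Phi$ is $2\sum_{\rm cyc}x\,G_n$. By Lemma
\ref{l:average}, this is a positive multiple of
$$k_0\,p\Sigma_3+k_1\,p^2(x^2+y^2+z^2)+k_2\,p^4 .$$
Applying $\ell$ and using Lemma \ref{l:ell}, we obtain
$$(k_0+k_1+k_2)\,\theta^2-(2k_1+7k_2)\,\tau\leq0 .$$
Finally, $k_0+k_1+k_2=3(n+6)$ and $2k_1+7k_2=3(n+3)(13n+14)$.
\end{proof}

\section{Betti numbers and crepant resolutions}\label{s:proof}
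\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
As $\theta>0$, Proposition \ref{p:lower} shows that $\tau>0$. Together with
Proposition \ref{p:upper}, it gives
\begin{equation}\label{e:both}
b_2(X)+2n-4\ \leq\ \frac{\theta^2-2\tau}{\tau}\ \leq\
\frac{(n+3)(13n+14)}{n+6}-2=\frac{13n^2+51n+30}{n+6}.
\end{equation}
The left-hand side is positive, so $\theta^2-2\tau>0$. By Lemma
\ref{l:chern}, $C(c_2^2)$ and $C(c_2^2-2c_4)$ are positive, and the middle
term of \eqref{e:both} is $5\,C(c_2^2)/C(c_2^2-2c_4)$. Taking reciprocals
yields \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{betti} and \ref{CR}]
By \eqref{e:both},
$$b_2(X)\leq\frac{11n^2+43n+54}{n+6}=11n-23+\frac{192}{n+6},$$
and $192/(n+6)\leq24$ for $n\geq2$. This is Corollary \ref{betti}.

Now let $Y$ be the resolution in Corollary \ref{CR}. By Yasuda \cite{Y}, a
crepant resolution of a complete Gorenstein orbifold has the same Betti
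numbers as the Chen--Ruan cohomology of the orbifold. In degree two, the
latter is the sum of $H^2(\cX)$ and one line for each connected twisted
sector of age one. It remains to apply Corollary \ref{betti} to $Y$.
\end{proof}

\subsection{The Hilbert scheme and the symmetric product}
Write $\nu(X)$ for the middle term of \eqref{e:main}, and let $S$ be a K3
surface. On $\Hilb^2(S)$, one has $c_2^2=828$, $c_4=324$ and $b_2=23$, so
all three terms of \eqref{e:main} equal $5/23$. More generally, the known
characteristic numbers of the Hilbert schemes (see \cite{BS,Saw}) give
$$\nu(\Hilb^n(S))=\frac{5(n+1)}{3n^2+16n+25}.$$
This is asymptotic to $5/(3n)$, while our lower bound is asymptotic to
$5/(13n)$. So the lower bound has the correct order. It also follows that
no improvement of the left-hand inequality alone can produce a sublinear
bound for $b_2$.

In contrast, $\nu([\Sym^n(S)])=0$, since the tangent bundle of $S^n$ is a
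sum of bundles pulled back from surfaces and hence has $\ch_4=0$. This
orbifold has a unique holomorphic $2$-form up to scale, but its restricted
holonomy group is $\Sp(1)^n$. Thus the holonomy hypothesis in Theorem
\ref{main} cannot be weakened to $h^{2,0}=1$. Although the symmetric
product stack and the Hilbert scheme have isomorphic cohomology rings in
the sense of \cite{FG,U}, only the Chern classes of the latter satisfy
\eqref{e:main}.

\end{document}
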